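\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sg}{\sigma}
\newcommand{\Sg}{\Sigma}
\newcommand{\Lm}{\Lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\del}{\partial}
\DeclareMathOperator{\dist}{dist}

\title{Discontinuous phase transition for persistence diagrams of spread-out random cubical filtrations}
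\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that independent percolation of higher-dimensional cells can have a first-order phase transition in finite dimensions.
We consider the spread-out cubical complex of range $L$ over $\Z^d$, and let its $k$-cells appear at independent uniform times, where $k\ge2$.
For $d\ge3$, large $L$, and any coefficient field, the probability that the boundary of a cell is filled by other cells jumps at a critical time.
Equivalently, the limiting Betti curve has a corner, and the density of the limiting persistence diagram is discontinuous.
We determine the location and the size of the jump as $L\to\infty$.
For $d\le2$, we prove that there is no jump for any $L$.
Thus the first-order transition known from the Linial--Meshulam complex survives at large finite range exactly in dimensions three and higher.
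The proof is a Peierls argument for the rank of a random matrix, which needs no symmetry between the two phases.
\end{abstract}

\section{Introduction}
The giant component of the Erd\H os--R\'enyi graph emerges continuously.
The higher-dimensional random complexes introduced by Linial and Meshulam~\cite{LM06} behave differently.
Linial and Peled~\cite{LP16} studied the proportion of simplices whose boundary is null-homologous over the reals, and proved that it jumps from zero to a positive value at the homological threshold.
Their model has no geometry, and it is natural to ask whether the jump is only a mean-field effect.

Random cubical sets are the basic lattice models of random topology.
Hiraoka and Tsunoda~\cite{HT18} proved a law of large numbers for their Betti numbers.
Following~\cite{HST18}, Hiraoka, Kanazawa, Miyanaga, and Tsunoda~\cite{HKMT} constructed the limiting persistence diagram of a random cubical filtration, and proved a large deviation principle around it.
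These theorems do not tell whether the limit detects a phase transition.
In degree zero there is no jump: by a theorem of Aizenman, Kesten, and Newman~\cite{AKN87}, the number of clusters per vertex in bond percolation is continuously differentiable in every dimension.
For percolation of plaquettes, sharp transitions are known in codimension one~\cite{ACCFR83,DS23}, and for giant cycles on a torus~\cite{DKS}.
To our knowledge, no first-order transition has been proved for independent cells of finite range on a lattice.

In this article we establish such a transition.
Our model is the higher-dimensional version of spread-out bond percolation.
In its simplest case $k=2$, all edges of $\Z^d$ of length at most $L$ are present, and each parallelogram formed by such edges is filled independently with probability $t$.
We prove that for $k\ge2$, $d\ge3$, and large $L$, the density of the limiting persistence diagram has a jump (Theorem~\ref{thm:main}).
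For $k=2$ it loses about $89\%$ of its value at a single time.
The range $L$ is fixed while the volume tends to infinity, so this is an actual discontinuity.
The condition on $d$ is optimal (Theorem~\ref{thm:low}).

The two phases are distinguished by whether the cycles are sparse or dense.
We show that an interface between them costs an amount of nullity of the boundary matrix proportional to its area.
The randomness of the cells acts as a random field, and the cost has to beat its fluctuations, as in the argument of Imry and Ma~\cite{IM75}.
There are two main obstacles.
First, the rank has no local description.
Random pinning provides an approximate one, but an error proportional to the volume would swamp the surface cost.
We therefore pin only near the interface, and use a dense cycle to hold the interface in place.
Second, no symmetry exchanges the phases.
We compare a droplet in one system with an environment supplied by a second system, and prove the stability of both by a joint induction on their size.

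We rely on several earlier ideas.
Pinning was developed for ranks of sparse random matrices in~\cite{CEGHR23}.
The use of the Euler characteristic after a bounded number of collapses is due to Aronshtam and Linial~\cite{AL15}.
That a large cycle is easily destroyed by random deletions is familiar from coding theory~\cite{TZ00}.
Long-range order in the random field Ising model was proved in~\cite{Im85,BK88}.
Our treatment of fluctuations is modeled on the proof of Ding and Zhuang~\cite{DZ24}, which uses the spin-flip symmetry and the coarse-graining of~\cite{Ch83,FFS84}.
Theorem~\ref{thm:low} adapts the rounding argument of Aizenman and Wehr~\cite{AW90}.
For Gibbs measures, first-order transitions near a mean-field limit were obtained in~\cite{LMP99,BC03}, and for Potts gauge theory with many states in~\cite{LMR89}.

The article is organized as follows.
Section~\ref{sec:model} contains the model and the results.
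In Section~\ref{sec:peierls}, we derive Theorem~\ref{thm:main} from four lemmas.
Two of them are proved in Section~\ref{sec:local}, and the other two in Appendices~\ref{sec:sparse} and~\ref{sec:chain}.
Section~\ref{sec:low} treats $d\le2$.

\section{Model and main results}\label{sec:model}
We fix integers $d\ge1$ and $k\ge2$ and a coefficient field $\F$, and write $K\coloneqq2k$.

\subsection{Spread-out cubical complex}
Let $\cS$ be the set of nonzero vectors in $\Z^d\cap[-L,L]^d$ whose first nonzero coordinate is positive, ordered lexicographically.
We set $D\coloneqq\#\cS$ and assume $D\ge k$.
A \textit{$q$-cube} is a pair $(v,I)$ with $v\in\Z^d$ and $I=\{s_1<\dots<s_q\}\subset\cS$.
Its vertices are the sums of $v$ and a subset of $I$, and its boundary is
\[
\del(v,I)\coloneqq\sum_{i=1}^q(-1)^{i-1}\bigl((v+s_i,I\setminus\{s_i\})-(v,I\setminus\{s_i\})\bigr).
\]
This complex is the quotient of the usual cubical lattice $\Z^D$ by a group of translations.
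Taking the standard basis for $\cS$ would give the usual cubical lattice $\Z^d$.

We call the $k$-cubes \textit{cells} and the $(k-1)$-cubes \textit{faces}, and often regard a cell as the set of its $K$ faces.
A face belongs to $\Delta\coloneqq2(D-k+1)$ cells, its \textit{cofaces}.
Two distinct cells share at most one face.

\subsection{Random cubical filtration model}
Give the cells independent birth times, uniform on $[0,1]$.
Let $X(t)$ consist of the full $(k-1)$-skeleton and the cells born by time $t$, and let $X^n(t)$ be its subcomplex induced on $[-n,n]^d$.
For a uniformly chosen cell $\sg=(0,I)$, set
\[
\theta(t)\coloneqq\P\bigl(\del\sg\text{ is the boundary of a finite $k$-chain in }X(t)\setminus\{\sg\}\bigr).
\]
This function is nondecreasing and left-continuous.

A new cell lowers the Betti number $\beta_{k-1}$ by one unless its boundary is already filled.
Hence Russo's formula and dominated convergence give
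\begin{equation}\label{eq:betti}
\lim_{n\to\infty}\frac{\beta_{k-1}(X^n(0))-\E[\beta_{k-1}(X^n(t))]}{(2n)^d}=\binom Dk\int_0^t(1-\theta(s))\,ds.
\end{equation}
All classes of degree $k-1$ are born at time $0$.
Thus the limiting persistence diagram has density $\binom Dk(1-\theta(t))$ on the segment $\{0\}\times(0,1)$, and a jump of $\theta$ is a corner of the limiting Betti curve.

\subsection{Main results}
Define
\[
J(m)\coloneqq m+(1-m)\log(1-m),\qquad c_*\coloneqq\min_{0<m\le1}\frac{J(m)}{m^K}.
\]
Since $K>2$ and $J'(1)=\infty$, there is a smallest minimizer $m_*\in(0,1)$, and $c_*<1$.
The second derivative of $c_*m^K-J(m)$ has at most two zeros in $(0,1)$, and by Rolle's theorem it has two in $(0,m_*)$.
It is therefore negative on $[m_*,1)$.
It follows that $m_*$ is the unique minimizer, that it is the largest solution of $m=1-\exp(-c_*Km^{K-1})$, and that
\begin{equation}\label{eq:stable}
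c_*K(K-1)m_*^{K-2}(1-m_*)<1.
\end{equation}

\begin{thm}\label{thm:main}
Let $d\ge3$ and $k\ge2$.
There exist $t_L\in(0,1)$ such that, as $L\to\infty$,
\[
Dt_L\to kc_*,\qquad\theta(t_L)\to0,\qquad\lim_{t\downarrow t_L}\theta(t)\to m_*^{2k}.
\]
In particular, there is $L_0=L_0(d,k)$ such that for all $L\ge L_0$ and every field, the density of the limiting persistence diagram of degree $k-1$ is discontinuous, and the limiting Betti curve is not differentiable.
\end{thm}

\begin{thm}\label{thm:low}
Let $d\le2$.
Then $\theta$ is continuous on $(0,1)$ for all $k$, $L$, and $\F$.
\end{thm}

\begin{rem}
The constant $c_*$ is the threshold of random $K$-XORSAT~\cite{PS16}.
For $k=2$ we have $c_*\approx0.977$ and $m_*^4\approx0.894$.
\end{rem}

\begin{rem}
We expect a jump also for the nearest-neighbor lattice in high dimensions, but our proof does not cover it.
We also do not exclude further small jumps, or identify $t_L$ with a transition from an area law to a perimeter law.
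\end{rem}

\section{Coexistence of two phases}\label{sec:peierls}
In this section and the next, $d\ge3$.
Subsection~\ref{ssec:systems} introduces the notation, and Subsection~\ref{ssec:lemmas} states four lemmas.
We carry out the Peierls argument in Subsection~\ref{ssec:peierls}, and prove Theorem~\ref{thm:main} in Subsection~\ref{ssec:proof}.

\subsection{Poisson systems}\label{ssec:systems}
The letters $C$ and $\kappa$ denote large and small positive constants that depend only on $d$ and $k$.
We take a large integer $r$ and set
\[
\ell=r^{d+4},\quad\tau=r^{-d(d+6)},\quad\zeta=\tau^4,\quad j=\lceil C_0\log r\rceil,\quad\eps=r^{-C_1},
\]
where $C_0$ is large and $C_1$ is large in terms of $C_0$.
In particular $\eps\le\zeta^3$.
Then we let $L$ be large.
The symbol $o(1)$ refers to $L\to\infty$ with $r$ fixed, uniformly in all other data.
The parameter $c$ ranges over $[c_*-\zeta,c_*+\zeta]$.

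Cut $\Z^d$ into cubes of side $\lfloor L/2\rfloor$, called \textit{blocks}.
We index them by $\Z^d$, with the max distance, and write $\Lm_n\coloneqq[-n,n]^d\cap\Z^d$.
For a set $A$ of blocks, $\del A$ is its nearest-neighbor edge boundary, and
\[
A_i\coloneqq\{x\in A\mid\dist(x,A^c)>ir\}.
\]
A cube $(v,I)$ is \textit{based} in the block containing $v$.
We identify a block with the $N$ faces based in it, where $N\asymp D^k$.
A cell \textit{meets} $A$ if one of its faces is in $A$, and \textit{lies in} $A$ if all are.
The faces of a cell are within distance $6$ of each other.

Let $\omega$ be a Poisson process on the cells with intensity $a\coloneqq cK/\Delta$, whose points carry independent uniform marks in $[0,1]$.
Its support has the law of the set of cells of $X(1-e^{-a})$, and on average $cN$ points are based in each block.
Let $\cF_A$ be generated by the points based in $A$.
We use the following inequality~\cite{Wu00}.
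If $Y$ is a function of a Poisson process of total intensity at most $\lambda$, and adding a point changes $Y$ by at most one, then
\begin{equation}\label{eq:conc}
\P(|Y-\E[Y]|\ge y)\le2\exp(-\kappa\min\{y^2/\lambda,y\}).
\end{equation}

\begin{df}
Let $U$ be a set of blocks.
In the \textit{system} $\Sg(U)$, the faces in $U$ are \textit{active} and the others are \textit{ghosts}.
A point $\sg$ of $\omega$ with $i<K$ ghost faces is a \textit{row} if its mark is at most $m_*^i$.
We identify it with the restriction of the vector $\del\sg$ to the active faces.
The system $\Sg(U)|_S$ retains only the rows lying in $S$.
We set
\[
\Sg^0_n\coloneqq\Sg(\Z^d)|_{\Lm_n},\qquad\Sg^1_n\coloneqq\Sg(\Lm_n).
\]
\end{df}

A \textit{cycle} of a finite system $\Sg$ is a linear relation among its rows, and $z(\Sg)$ is the dimension of the space of cycles.
A row is \textit{cyclic} if it occurs in a cycle.
No active face belongs to exactly one cyclic row.
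To \textit{pin} a face is to add its unit vector as a further row.
For a set $F$ of active faces, $\sg\subset F$ means that all active faces of $\sg$ are in $F$.

By the Mecke formula, $\E[z(\Sg^i_n)]$ is convex in $c$, and its derivative is $1/c$ times the expected number of cyclic rows.
The two systems differ only near $\del\Lm_n$.
As in~\eqref{eq:betti}, we have for $i=0,1$ and $t=1-e^{-a}$
\begin{equation}\label{eq:zbar}
\frac{\E[z(\Sg^i_n)]}{N|\Lm_n|}\to\bar z(c),\qquad\bar z'(c\pm)=t+(1-t)\theta(t\pm).
\end{equation}

Next we define a local set of faces that contains every cycle.
Consider the tree of non-backtracking walks from an active face $f$ in the incidence graph of rows and active faces of $\Sg(U)$.
We put $f\in F^+$ if this tree has a rooted subtree in which every row has all its children, and every face of the first $j$ generations of faces has a child.
For a set $F$ of active faces and a set $A$ of blocks, let
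\[
\chi_F(A)\coloneqq\sum_{\text{rows }\sg\subset F}\frac{|\sg\cap A|}K-|F\cap A|,\qquad\chi^+\coloneqq\chi_{F^+},
\]
where $|\sg\cap A|$ counts ghosts as well.
A \textit{cocycle} is a function $F^+\to\F$ annihilating all rows $\sg\subset F^+$.
Let $g(A)$ be the dimension of the space of cocycles supported in $A$, a superadditive function of $A$.
Every cyclic row is contained in $F^+$, so for finite $U$ the rank-nullity theorem gives
\begin{equation}\label{eq:euler}
z(\Sg(U))=\chi^+(\Z^d)+g(\Z^d).
\end{equation}
Both $\chi^+(A)$ and $g(A)$ depend only on the system within distance $r$ of $A$.

When the incidence graph is explored, a new face equals a given one with probability $O(1/\Delta)$.
Hence the neighborhoods of finitely many distinct faces converge, as $L\to\infty$, to independent Poisson Galton--Watson trees.
In the absence of ghosts, the limit of $\P(f\in F^+)$ is the $j$th iterate of $m\mapsto1-\exp(-cKm^{K-1})$ started from $1$.
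By~\eqref{eq:stable}, it is within $\zeta^2$ of the largest fixed point $m(c)=m_*+O(\zeta)$.
A ghost enters this monotone recursion with the value $m_*$.
Thus, for every $U$,
\begin{equation}\label{eq:tree}
\begin{gathered}
\text{the events $\{f\in F^+\}$ for active $f$ are asymptotically independent,}\\
\text{with probabilities $m_*+O(\zeta)$.}
\end{gathered}
\end{equation}
Up to the difference between depths $j-1$ and $j$, a row is contained in $F^+$ exactly when at most one of its faces is outside $F^+$ in its absence.
So the mean of $\chi^+$ per block in $\Sg(\Z^d)$ is $\bar\chi=N\{c\,m(c)^K-J(m(c))+O(\zeta^2)\}$.
In particular,
\begin{equation}\label{eq:chibar}
|\bar\chi|\le C\zeta N,\qquad\text{and}\qquad\bar\chi\ge\kappa\zeta N\quad\text{if }c=c_*+\zeta.
\end{equation}

\subsection{Statement of four lemmas}\label{ssec:lemmas}
Let $\vt=\vt(d,k)>0$ be small.
A block is \textit{dense} in a finite system if it consists of ghosts or meets at least $\vt N$ cyclic rows.
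It is \textit{void} if there is no dense block within distance $r$.
The first lemma says that void blocks meet very few cyclic rows.

\begin{lem}\label{lem:sparse}
There are events ``$x$ is bad'', of probability $o(1)$ and determined by $\omega$ within distance $2r$ of $x$, with the following property.
In any finite subsystem of any $\Sg(U)$, a void block that is not bad meets at most $e^{-\kappa r}N$ cyclic rows.
\end{lem}

A \textit{contour} is a finite nonempty set $H$ of blocks such that the set $G$ of blocks within distance $\ell$ of an endpoint of an edge of $\del H$ is connected.
It \textit{surrounds} $x$ if the bounding box of $G$ contains $x$.
At most $C^p$ contours with $|G|=p$ surround a given block.

\begin{lem}\label{lem:chain}
Let $Z$ be $z(\Sg^0_n)$ or $z(\Sg^1_n)$, and let $x$ be a block.
With probability $1-o(1)$, for all contours surrounding $x$ and all finite sets $A$ whose boundary edges have an endpoint in $G$,
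\[
\bigl|\E[Z\mid\cF_A]-\E[Z]\bigr|+\bigl|\E[Z\mid\cF_{A^c}]-Z\bigr|\le\tau^2N|G|.
\]
\end{lem}

The third lemma gives the cost of an interface.
We use it in two cases, where $P$ denotes the side of the contour that is not void:
\begin{itemize}
\item[(0)] $U=\Z^d$, $P=H\subset\Lm_{n+r}$, and $S=P\cap\Lm_n$;
\item[(1)] $U=\Lm_n$, $H\subset\Lm_{n-r}$, and $S=P=H^c$.
\end{itemize}
In both cases $\chi^+$ and $g$ refer to $\Sg(U)$, and we set
\[
\Sg'\coloneqq\Sg(U)|_S,\quad A\coloneqq\{x\mid\dist(x,P^c)\ge\ell/2\},\quad B\coloneqq\{x\notin A\mid\dist(x,P)\le r\}.
\]
Let $\Omega_H$ be the following event.
There is a set $W$ of at most $e^{-\sqrt r}N|G|$ points of $\omega$, each meeting both $P$ and $P^c$, such that no block of $P\cap G_3$ is void in $\Sg'$ once the faces of $W$ are pinned.

\begin{lem}\label{lem:wall}
Outside an event of probability $\exp(-\eps^6N|G|)$, the event $\Omega_H$ implies
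\begin{equation}\label{eq:wall}
\E[z(\Sg')\mid\cF_{G^c}]\le\E[\chi^+(A\cup B)+g(A)\mid\cF_{G^c}]-\tau N|G|.
\end{equation}
\end{lem}

Stability of the two phases is expressed by the following properties of $c$.
\begin{itemize}
\item[$(0_n)$] Each block is void in $\Sg^0_n$, except with probability at most $e^{-r}$.
\item[$(1_n)$] For each block, the probability that it can be made void in $\Sg^1_n$ by deleting at most $\tau N$ rows is at most $e^{-r}$.
\end{itemize}
They hold \textit{strictly} if $e^{-r}$ can be replaced by $e^{-r}/2$.
The probabilities are continuous and monotone in $c$, so that $(0_n)$ is preserved by decreasing $c$ and $(1_n)$ by increasing $c$.
By Lemma~\ref{lem:sparse} and the Cauchy--Schwarz inequality, $(0_n)$ implies for every block $x$ that
\begin{equation}\label{eq:slope0}
\E[\#\{\text{cyclic rows of $\Sg^0_n$ meeting }x\}]\le e^{-\kappa r}N.
\end{equation}
The last lemma contains the counterpart for the other phase.

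\begin{lem}\label{lem:bulk}
We have $\bar z(c_*)=o(1)$.
Furthermore, $(1_n)$ implies the following for $\Sg^1_n$.
\begin{enumerate}
\item The restrictions of the cocycles to any block form a space of expected dimension at most $\tau^3N$.
\item The expected number of cyclic rows based in any block of $\Lm_{n-6}$ is at least $(m_*^K-\tau)cN$.
\end{enumerate}
\end{lem}

\subsection{The Peierls argument}\label{ssec:peierls}
For finite $A$, we define two translation-invariant quantities, both computed in $\Sg(\Z^d)$:
\[
w_0(A)\coloneqq\E[z(\Sg(\Z^d)|_A)],\qquad w_1(A)\coloneqq\bar\chi|A|+\E[g(A_1)].
\]
Let $\alpha_i\coloneqq w_i(\Lm_n)/|\Lm_n|$, and write $g_n$ for the function $g$ of $\Sg^1_n$.
In this subsection, $\lesssim$ and $\gtrsim$ allow an additive error $C\tau^2N|G|$.

\begin{lem}\label{lem:linear}
Assume $(0_n)$ and $(1_n)$.
For $A\subset\Lm_n$, the following hold up to errors $C\tau^2N|\del A|$:
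\begin{gather*}
w_0(\Lm_n)-w_0(\Lm_n\setminus A)=w_0(A)=\alpha_0|A|,\\
\bar\chi|A|+\E[g_n(\Lm_n)-g_n(\Lm_n\setminus A)]=w_1(A)=\alpha_1|A|.
\end{gather*}
\end{lem}
\begin{proof}
Consider the cycles of $\Sg^0_n$ or the cocycles of $\Sg^1_n$, with coordinates grouped by their base blocks.
Let $\delta(A)$ be the expected dimension of the subspace supported in $A$.
By~\eqref{eq:slope0} and Lemma~\ref{lem:bulk}, the vectors vanishing within distance $r$ of $\del A$ have expected codimension at most $\tau^2N|\del A|$.
The parts of such a vector in $A$ and in $A^c$ are again cycles, respectively cocycles.
This proves the first equality in each line.
It also shows that, up to the same error, $\delta(A)+\delta(\Lm_n\setminus A)=\delta(\Lm_n)$, and $\delta(A)$ equals $w_0(A)$, respectively $w_1(A)-\bar\chi|A|$.

Add the blocks of $\Lm_n$ in a fixed order, and let $\xi_x$ be the increment of $\delta$ at $x$.
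Since $\delta$ is supermodular, $\delta(A)\le\sum_{x\in A}\xi_x$, with equality for $A=\Lm_n$.
Applying this also to $\Lm_n\setminus A$, and adding $\bar\chi$ to $\xi_x$ if $i=1$, we obtain
\begin{equation}\label{eq:additive}
w_i(A)=\sum_{x\in A}\xi_x+O(\tau^2N|\del A|).
\end{equation}
Now cut $A$ by a uniformly shifted tiling by translates of $\Lm_n$.
The expected total boundary of the pieces is at most $|\del A|+C|A|/n\le C|\del A|$.
By~\eqref{eq:additive}, we may replace $w_i(A)$ by the sum over the pieces.
Translate each tile onto $\Lm_n$ and apply~\eqref{eq:additive} to the translated piece.
Every block of $A$ lands at a uniform position, so averaging gives the second equalities.
\end{proof}

\begin{prop}\label{prop:peierls}
Assume $(0_n)$ and $(1_n)$, and let $n'\in\{n,n+1\}$.
\begin{enumerate}
\item If $\alpha_0\ge\alpha_1-C\tau^2N/n$, then $(0_{n'})$ holds strictly.
\item If $\alpha_1\ge\alpha_0$, then $(1_{n'})$ holds strictly.
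\end{enumerate}
\end{prop}
\begin{proof}
Fix a block $x$.
The following statements hold with probability $1-o(1)$, simultaneously for all contours surrounding $x$.
\begin{itemize}
\item The conclusions of Lemmas~\ref{lem:chain} and~\ref{lem:wall} hold for the systems of sizes $n$ and $n'$.
\item At most $e^{-r}|G|$ blocks of $G$ are bad. This follows from the finite range of dependence and a union bound.
\item The variables $z(\Sg')$ and $Y_2$ below are within $\tau^2N|G|$ of their conditional expectations given $\cF_{G^c}$. This follows from~\eqref{eq:conc}.
\end{itemize}
We work on this event.

Let $V$ be the set of blocks that are not void in $\Sg^0_{n'}$ in case~1.
In case~2, let it be the set of void blocks of $\Sg^1_{n'}$ after the deletion of at most $\tau N$ rows.
In both cases $V$ is finite, and we must show $x\notin V$.
Suppose otherwise.
Split $\del V$ according to the connected components of its $\ell$-neighborhood.
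Each part meets every lattice square in an even number of edges, so it is the boundary of a contour, and $V$ is the sum modulo $2$ of these contours.
Choose one surrounding $x$ with a maximal bounding box.
The indicator of any other is constant on $G$, hence zero by maximality.
Thus $V\cap G=H\cap G$.
Since $H$ lies in the bounding box of $V$, we are in case~(0) or~(1) of Lemma~\ref{lem:wall}, with $n'$ for $n$.

Let $W$ be the set of cyclic rows meeting both $P$ and $P^c$.
Each meets a void block of $G$, so $|W|\le e^{-\sqrt r}N|G|$ by Lemma~\ref{lem:sparse}.
Cyclic rows lying in $P$ stay cyclic in $\Sg'$ when the faces of $W$ are pinned.
Hence $\Omega_H$ occurs, and
\begin{equation}\label{eq:gain}
\E[\chi^+(A\cup B)+g(A)\mid\cF_{G^c}]\gtrsim z(\Sg')+\tau N|G|.
\end{equation}

\emph{Case 1.}
Let $A'\coloneqq\{y\mid\dist(y,P^c)\ge\ell/4\}\subset\Lm_{n-r}$, and set
\[
Y_1\coloneqq\E[z(\Sg^0_{n'})\mid\cF_{H^c}]-z(\Sg^0_{n'}),\qquad
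Y_2\coloneqq\E[z(\Sg^1_n)\mid\cF_{A'}]-\E[z(\Sg^1_n)].
\]
The nullity of $\Sg^0_{n'}$ is always at least the sum of the nullities of its restrictions to $H$ and $H^c$.
In the present configuration it exceeds this sum by at most $|W|$.
Since $A'\subset S$, we get $Y_1\gtrsim w_0(A')-z(\Sg')$.

For $Y_2$, use~\eqref{eq:euler} and $g_n(\Lm_n)\ge g(A)+g_n(\Lm_n\setminus A')$.
The last term and the part of $\chi^+$ outside $A'$ are independent of $\cF_{A'\setminus G}$.
By Lemma~\ref{lem:linear},
\[
\E[Y_2\mid\cF_{G^c}]\gtrsim\E[\chi^+(A')+g(A)\mid\cF_{G^c}]-w_1(A').
\]
By~\eqref{eq:chibar}, we may replace $\chi^+(A')$ here with $\chi^+(A\cup B)$.
Then~\eqref{eq:gain} and Lemma~\ref{lem:linear} yield
\[
Y_1+Y_2\gtrsim w_0(A')-w_1(A')+\tau N|G|\gtrsim\tau N|G|.
\]
This contradicts Lemma~\ref{lem:chain}.

\emph{Case 2.}
Let $z_H\coloneqq z(\Sg(\Z^d)|_H)$, and set
\[
Y_1\coloneqq\E[z(\Sg^1_{n'})\mid\cF_{(H\cup G)^c}]-z(\Sg^1_{n'}),\qquad
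Y_2\coloneqq\E[z(\Sg^0_n)\mid\cF_H]-\E[z(\Sg^0_n)].
\]
We have $z(\Sg^1_{n'})\le z(\Sg')+z_H+|W|+\tau N\lesssim z(\Sg')+z_H$, because $|G|\ge\ell^d$ makes the term $\tau N$ at most $\ell^{-d}\tau N|G|$; in this case we allow that additional error in $\lesssim$ and $\gtrsim$.
The complement of $A\cup B$ is $H_1$.
By~\eqref{eq:euler} and $g(\Z^d)\ge g(A)+g(H_1)$, the conditional expectation in $Y_1$ is $\gtrsim$ the left side of~\eqref{eq:gain} plus $w_1(H)$.
Hence $Y_1\gtrsim w_1(H)-z_H+\tau N|G|$.
On the other hand, $H\subset\Lm_n$ and
\[
Y_2\ge z_H+w_0(\Lm_n\setminus H)-w_0(\Lm_n)\gtrsim z_H-w_0(H).
\]
By Lemma~\ref{lem:linear}, we obtain $Y_1+Y_2\ge\tau N|G|/2$, which again contradicts Lemma~\ref{lem:chain}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:proof}
Let $I_n$ be the closed interval of those $c\in[c_*-\zeta,c_*+\zeta]$ that satisfy $(0_n)$ and $(1_n)$.
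We prove by induction that $I_n\ne\emptyset$.
Property $(1_1)$ is trivial, since every block is close to a ghost block.
Property $(0_1)$ follows from Case~1 above, in which $A'$ is then empty and no hypothesis is used.

Let $I_n=[c_1,c_2]$.
By Proposition~\ref{prop:peierls}, each of its points satisfies $(0_{n+1})$ or $(1_{n+1})$.
Both are closed conditions, so it suffices to check that $c_1$ satisfies the first and $c_2$ the second.

If $c_1>c_*-\zeta$, then $(1_n)$ does not hold strictly at $c_1$.
Hence $\alpha_0>\alpha_1$ there, and $(0_{n+1})$ follows.
Suppose that $c_1=c_*-\zeta$, so that $(1_n)$ holds for all $c$.
By~\eqref{eq:euler}, \eqref{eq:tree}, and Lemma~\ref{lem:linear}, the difference $\E[z(\Sg^1_n)]-w_1(\Lm_n)$ varies with $c$ by at most $C\tau^2N|\del\Lm_n|$.
Lemma~\ref{lem:bulk} then gives
\[
\alpha_1(c_1)\le\alpha_1(c_*)-\kappa\zeta N+C\tau^2N/n.
\]
Tiling a large box by translates of $\Lm_n$ in~\eqref{eq:euler} shows $\alpha_1(c_*)\le\bar z(c_*)N=o(N)$.
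Since $\alpha_0\ge0$, we again get $(0_{n+1})$.

If $c_2<c_*+\zeta$, then $(0_n)$ does not hold strictly at $c_2$, so $\alpha_1>\alpha_0$.
If $c_2=c_*+\zeta$, then superadditivity, \eqref{eq:slope0}, and~\eqref{eq:chibar} give
\[
\alpha_0(c_2)\le\bar z(c_*)N+C\zeta e^{-\kappa r}N<\bar\chi\le\alpha_1(c_2).
\]
In both cases $(1_{n+1})$ holds, which completes the induction.

Choose a point from each $I_n$, and let $c_L$ be an accumulation point of these choices.
By convexity and~\eqref{eq:zbar}, the normalized derivatives of $\E[z(\Sg^i_n)]$ along the corresponding subsequence accumulate in $[\bar z'(c_L-),\bar z'(c_L+)]$.
Therefore~\eqref{eq:slope0} and Lemma~\ref{lem:bulk} yield
\[
\bar z'(c_L-)\le Ce^{-\kappa r},\qquad\bar z'(c_L+)\ge m_*^K-\tau.
\]
A cell whose boundary lies in the span of the rows is contained in $F^+$.
Thus~\eqref{eq:tree}, which remains valid for slightly larger $c$, gives $\bar z'(c_L+)\le m_*^K+C\zeta$.
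Set $t_L\coloneqq1-\exp(-c_LK/\Delta)$, and let $r\to\infty$ sufficiently slowly with $L$.
The theorem follows from~\eqref{eq:zbar}, since none of our estimates depends on $\F$.\qed

\section{Local estimates for the rank}\label{sec:local}
In this section, we prove Lemmas~\ref{lem:wall} and~\ref{lem:bulk}.
Subsection~\ref{ssec:pin} describes the row space after a small perturbation.
Subsection~\ref{ssec:energy} turns this description into an energy inequality, which we apply in Subsection~\ref{ssec:twolemmas}.

\subsection{Pinning}\label{ssec:pin}
Let $G$ be a finite set of blocks, and let $\Sg'=\Sg(U)|_S$ be a finite system.
The set $F^+$ refers to $\Sg(U)$.
The points based outside $G$ may have any law independent of the points in $G$; for instance, they may be fixed.
Inside $G$, we allow $c$ to depend on the block, within $3\zeta$ of $c_*$.

We perturb $\Sg'$ in three ways.
We add independent rows so that its intensity on the cells based in $G_1$ is multiplied by $1+\eps$, and call the resulting intensity $a_\sg$.
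We pin a fixed set of at most $\eps N|G|$ active faces in $G_1$.
Finally, we pin a random set $\Pi$ containing each face of $G_1$ independently with probability $\pi\in[\eps,2\eps]$; ghosts count as zero vectors.
Let $\cR$ be the resulting row space.
An active face is \textit{frozen} if it lies in $\cR$, and \textit{free} otherwise.
Let $F$ be the set of frozen faces.

A quantity is \textit{negligible} if its expectation is $O(\zeta N|G|)$.
For quantities indexed by faces or cells, $\approx$ means that the total absolute error within distance $6$ of $G_2$ is negligible, each cell being counted with weight $a$.

The expected number of faces and rows within $2j+4$ steps of an added row or pin in the incidence graph is at most $C^j\eps N|G|\le\zeta^3N|G|$.
Away from these, every frozen face belongs to $F^+\cap S$.
So $F\setminus(F^+\cap S)$ and the rows meeting it are negligible.

A \textit{random tree} is formed from a face by attaching cells one at a time according to a fixed pattern, each a uniform coface of a face already present.
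Its size may depend on $r$, and its depth is at most $3$.

\begin{lem}\label{lem:indep}
Start a random tree from a uniform face within distance $12$ of $G_2$.
With probability $1-o(1)$, its faces are distinct and its free faces are linearly independent modulo $\cR$.
In particular, the cells $\sg\in\cR$ with $\sg\not\subset F$ form a fraction $o(1)$ of the cells in this region, on average.
\end{lem}
\begin{proof}
The incidence graph of cells and faces is biregular, so we may regard the tree as grown from any one of its faces $f$.
Let $O$ be the set of its other faces.
Each of them equals a given face with probability $O(1/\Delta)$, which gives distinctness.

The density of $\Pi\cup O$ with respect to $\Pi$ is $\E_O[\pi^{-|O|}\1\{O\subset\Pi\}]$.
Its second moment is $\E[\pi^{-|O\cap O'|}]=1+o(1)$, where $O'$ is an independent copy of $O$.
The two laws are thus at total variation distance $o(1)$.
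Pinning $O$ only enlarges $\cR$, so the probability that it turns $f$ from free to frozen is $o(1)$.
Now sum over the positions of $f$ in the pattern.
\end{proof}

For an active face $f$, define
\[
h_f\coloneqq\sum_{\sg\ni f}a_\sg\1\{\sg\setminus\{f\}\subset F\},\qquad m_f\coloneqq1-e^{-h_f},
\]
and set $m_f\coloneqq m_*$ for a ghost.
Note that $m_f=0$ for active faces outside $S$.

\begin{lem}\label{lem:cavity}
Let $f_1,\dots,f_i$ be the active faces of a cell, and let $\varphi$ be a fixed bounded Lipschitz function.
For every $M\subset\{1,\dots,i\}$,
\[
\E\Bigl[\varphi(h_{f_1},\dots,h_{f_i})\prod_{l\in M}\1_F(f_l)\Bigr]\approx\E\Bigl[\varphi(h_{f_1},\dots,h_{f_i})\prod_{l\in M}m_{f_l}\Bigr].
\]
Furthermore, $\E[(m_f-m_*)_+]\approx0$.
\end{lem}
\begin{proof}
We may assume that no $f_l$ is pinned.
Remove all rows through the $f_l$, and let $F^\circ$ and $h^\circ$ refer to the remaining system.
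Its law is the original one conditioned on an event of probability at least $\kappa$, so Lemma~\ref{lem:indep} applies to it.

Except with probability $\zeta$, the number of removed rows is bounded in terms of $r$.
The given cell, these rows, and one further uniform coface of some $f_l$ then form a tree whose law has bounded density with respect to a random tree.
Its faces outside $F^\circ$ are therefore independent.
Consequently, restoring the rows freezes $f_l$ exactly when one of the rows through $f_l$ has all its other active faces in $F^\circ$.
It freezes none of the other faces of the further coface, so $\E|h_{f_l}-h^\circ_{f_l}|\approx0$.
Given the remaining system, the numbers of such rows at the different $f_l$ are, up to an error $o(1)$, independent Poisson variables with means $h^\circ_{f_l}$.
This proves the first assertion.

For the second, replace $F$ by $F^+$ in the definition of $h_f$.
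By~\eqref{eq:tree}, the resulting sum has mean at most $c_*Km_*^{K-1}+C\zeta$ and variance $o(1)$.
\end{proof}

Call a row of the perturbed system \textit{useful} if it becomes cyclic when all faces of $F\cap G_1$ are pinned.

\begin{lem}\label{lem:useful}
We can choose $\pi$ so that the useful rows that meet $G_2$ and are not contained in $F$ are negligible.
\end{lem}
\begin{proof}
By the Mecke formula, consider a cell $\sg$ added to the system.
By Lemma~\ref{lem:indep}, we may assume $\sg\notin\cR$.
If $\sg$ is a row of the stated kind, then adding it freezes a free face of $G_1$.
So $\sg$ is proportional to that face modulo $\cR$.
Also, $\sg$ had at least two free faces.
For a free face $f$, let $\cG_f$ be the set of its cofaces with these two properties.
It suffices to show $\P(f\text{ is free},\,|\cG_f|\ge\zeta\Delta)\approx0$.

By Lemma~\ref{lem:indep}, on average only $o(\Delta^2)$ pairs in $\cG_f$ are proportional to each other modulo $\cR$.
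Choose a corresponding free face of $G_1$ for each proportionality class, and raise $\pi$ by $s\coloneqq\eps\zeta$.
If $|\cG_f|\ge\zeta\Delta$, Chebyshev's inequality shows that at least $s\zeta\Delta/2$ cofaces of $f$ enter the row space, up to an event of average probability $o(1)$.
By Lemma~\ref{lem:indep} for the new system, $f$ is then frozen, with the same kind of exception.
The sum over $f$ of the probabilities in question is thus at most the increase of $\E|F\cap G_1|$, plus $o(N|G|)$.
For one of the values $\pi=\eps+is$ with $0\le i<1/\zeta$, this increase is at most $\zeta N|G|$.
\end{proof}

We fix such a $\pi$.

\begin{lem}\label{lem:span}
Let $\widetilde F$ be a set of active faces of $S$ containing $F\cap F^+\cap S$ and $F^+\cap(S\setminus G_2)$.
The cyclic rows of $\Sg'$ not contained in $\widetilde F$ are negligible.
Moreover, consider the functions on $\widetilde F$ annihilating all rows $\sg\subset\widetilde F$ of $\Sg'$.
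Their restrictions to $\widetilde F\cap F\cap G_3$ form a space of negligible dimension.
\end{lem}
\begin{proof}
Pin $F\cap G_3$ in the perturbed system, and consider the rows of $\Sg'$ that are now cyclic.
Up to negligible exceptions, those meeting $G_2$ lie in $F\cap F^+$ by Lemma~\ref{lem:useful}.
The others are too far from $G_3$ for the new pins to matter within $j$ generations, so they lie in $F^+$, again up to negligible exceptions.
This proves the first assertion.
Each face of $F\cap G_3$ is a linear combination of these cyclic rows and of the rows and pins of the perturbation.
A function as in the statement, extended by zero, therefore vanishes on $F\cap G_3$ once it satisfies a negligible number of further linear conditions.
\end{proof}

\subsection{The energy inequality}\label{ssec:energy}
For a cell $\sg$, a set $B$ of blocks, and a block $x$, define
\begin{gather*}
e_\sg\coloneqq\frac1K\sum_{f\in\sg}\frac{J(m_f)}{c_*}-\prod_{f\in\sg}m_f,\qquad
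\cE(B)\coloneqq\frac{c_*}\Delta\sum_\sg|\sg\cap B|\,\E[e_\sg],\\
u_x\coloneqq\frac1N\sum_{f\in x}\E|m_f-m_*|.
\end{gather*}
By the definition of $c_*$ and the AM--GM inequality, $e_\sg\ge0$.
Equality holds only if the $m_f$ are all $0$ or all $m_*$.

By Lemma~\ref{lem:cavity} and~\eqref{eq:tree}, the expected size of $(F\triangle F^+)\cap T$ is at most $N\sum_{x\in T}u_x+C\zeta N|G|$ for $T\subset G_2$.
Since face degrees are Poisson, it follows that
\begin{equation}\label{eq:rows}
\E[\#\{\text{rows meeting }(F\triangle F^+)\cap T\}]\le rN\sum_{x\in T}u_x+Cr\zeta N|G|.
\end{equation}

\begin{lem}\label{lem:energy}
Let $B\subset G_3$.
Suppose that each cell meeting both $B$ and $B^c$ lies in $S$ or in $U\setminus S$.
Let $T$ be the set of blocks of $S$ within distance $6$ of $\del B$.
Then
\[
\E[\chi^+(B)-\chi_F(B)]\ge\cE(B)-CN\sum_{x\in T}u_x-C\zeta N|G|.
\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:indep}, an added cell typically ends up inside $F$ exactly when it had at most one free face.
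Put $a_*\coloneqq c_*K/\Delta$.
For $f\in\sg$, let $p_{\sg,f}\coloneqq(1-m_f)\prod_{f'\in\sg\setminus\{f\}}m_{f'}$ if $f$ is an active face of $S$, and $p_{\sg,f}\coloneqq0$ otherwise.
The Mecke formula and Lemma~\ref{lem:cavity} show that the expected number of rows at $\sg$ contained in $F$ is, up to a negligible total error,
\[
a_*\E\Bigl[\prod_{f\in\sg}m_f+\sum_{f\in\sg}p_{\sg,f}\Bigr].
\]
For active $f$, Lemma~\ref{lem:cavity} also gives
\[
\P(f\in F)-a_*\sum_{\sg\ni f}\E[p_{\sg,f}]
\approx\E[m_f]-\E[h_f\1\{f\notin F\}]\approx\E[J(m_f)].
\]
By~\eqref{eq:tree}, both formulas hold for $F^+$ and $\Sg(U)$, with every $m_f$ replaced by $m_*$ and $S$ by $\Z^d$.
Denote the corresponding $p_{\sg,f}$ by $p^+_{\sg,f}$.

Subtract, and distribute $J(m_f)-J(m_*)$ equally among the cofaces of $f$.
Since $J(m_*)=c_*m_*^K$, we find that $\E[\chi^+(B)-\chi_F(B)]$ equals, up to a negligible error,
\[
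\cE(B)+\sum_\sg\sum_{f\in\sg}\Bigl(\1_B(f)-\frac{|\sg\cap B|}K\Bigr)\E\Bigl[\frac{J(m_f)-J(m_*)}\Delta+a_*(p_{\sg,f}-p^+_{\sg,f})\Bigr].
\]
Only cells meeting both $B$ and $B^c$ contribute to the double sum.
If such a cell lies in $U\setminus S$, the expectation does not depend on $f$, and the contribution is zero.
If it lies in $S$, the contribution is $O(a_*\sum_{f\in\sg}\E|m_f-m_*|)$.
\end{proof}

Call a block $x$ \textit{rich} if the cells $\sg\in\cR$ meeting it have total intensity $\sum a_\sg\ge\vt N/8$.
Call a block \textit{served} if a rich block or a ghost block lies within distance $r$.

Fix a small $\eta=\eta(d,k)>0$.
A face is \textit{low} if $m_f\le\eta$, and \textit{high} if $|m_f-m_*|\le\eta$.
A cell is \textit{mixed} unless its faces are all low or all high.
Mixed cells have $e_\sg\ge\kappa$.
By Lemma~\ref{lem:indep}, all but $o(|G|)$ of the rich blocks $x$ in $G_2$, in expectation, satisfy $\sum_{f\in x}h_f\ge\vt N/10$.
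As $h_f\le2K$, a fraction at least $\kappa$ of their faces are not low.

Take independent uniform faces $(v,I)$ and $(v',I')$ in equal or adjacent blocks.
With probability $1-o(1)$, they are joined by a chain of $k$ cells.
The first uses the direction $\pm(v'-v)$ to reach $(v',I)$, and the others exchange the directions one at a time, in random order.
Each cell of the chain equals a given cell with probability at most $C/(N\Delta)$.
A chain from a face that is not low to a face that is not high contains a mixed cell.
Concatenate such chains along a path of blocks.
For a served block $x$ and a block $y$ equal or adjacent to it, we obtain, apart from the above exceptions,
\begin{equation}\label{eq:chain}
\frac{\#\{f\in y\text{ not high}\}}N\le\frac{Ca_*}N\sum_{\sg\text{ based within }r+2\text{ of }x}e_\sg+o(1).
\end{equation}

\begin{lem}\label{lem:relax}
Let $Q\subset G_4$ be at distance more than $r$ from $S^c$.
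Suppose that the expected number of blocks of $Q$ that are not served is at most $\zeta|G|$.
Then
\[
\sum_{x:\,\dist(x,Q^c)\ge\ell/8}u_x\le Cr^{d+1}\zeta|G|.
\]
\end{lem}
\begin{proof}
Write $\Phi_i\coloneqq\sum_{x\in Q_i}u_x$, and let $\widehat F\coloneqq F\cup(F^+\cap Q_i)$.
By Lemma~\ref{lem:useful}, all but negligibly many of the rows contained in $\widehat F$ but not in $F$ are not useful.
They are then linearly independent modulo the span of $F\cap G_1$, so there are at most $|\widehat F\setminus F|$ of them.
This bounds $\chi^+(Q_i)-\chi_F(Q_i)$ by a negligible term plus the number of rows meeting $F\triangle F^+$ near $\del Q_i$.
By~\eqref{eq:rows} and Lemma~\ref{lem:energy},
\begin{equation}\label{eq:cacc}
\cE(Q_i)\le CrN(\Phi_{i-1}-\Phi_{i+1}+\zeta|G|).
\end{equation}

Let $h_*\coloneqq c_*Km_*^{K-1}$.
For an active face $f$ in $Q$, Lemma~\ref{lem:cavity} gives $\E[(h_f-h_*)_+]\approx0$ and
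$\E[h_f]\approx a_*\sum_{\sg\ni f}\E\prod_{f'\in\sg\setminus\{f\}}m_{f'}$.
Also $m_*-m_f\le(1-m_f)(h_*-h_f)$.
Hence, up to a negligible total error,
\[
\E|m_f-m_*|\le\P(f\text{ is not high})+\frac\gamma{\Delta(K-1)}\sum_{\sg\ni f}\ \sum_{f'\in\sg\setminus\{f\}}\E|m_{f'}-m_*|,
\]
where $\gamma\coloneqq c_*K(K-1)m_*^{K-2}(1-m_*+\eta)$.
By~\eqref{eq:stable}, $\gamma<1$ for small $\eta$.

Sum over the faces in $Q_{i+2}$, and use~\eqref{eq:chain} and~\eqref{eq:cacc}.
The averaging operator on the right is symmetric, so
\[
\Phi_{i+3}\le Cr^{d+1}(\Phi_{i-1}-\Phi_{i+3}+\zeta|G|).
\]
Thus the excess of $\Phi_i$ over $Cr^{d+1}\zeta|G|$ shrinks by a factor $1-\kappa r^{-d-1}$ when $i$ increases by four.
We can iterate $\kappa\ell/r=\kappa r^{d+3}$ times, and the conclusion follows.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:wall} and~\ref{lem:bulk}}\label{ssec:twolemmas}
We first pass from dense blocks to rich blocks.
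Here density refers to $\Sg'$ with the fixed pins only.

\begin{lem}\label{lem:rich}
An active block of $G_2$ is dense but not rich with probability $o(1)$.
Furthermore, suppose that the blocks of a set $\cP\subset G_2\cap U$ are simultaneously dense with probability at least $\exp(-\eps^5N|G|)$, the points outside $G$ being fixed.
Then with probability $1-o(1)$, at most $C\eps|G|$ of them are not rich.
\end{lem}
\begin{proof}
Let $\cP'\subset G_2\cap U$ be a set of blocks at mutual distances greater than $6$.
Let the added rows meeting $\cP'$ arrive in continuous time, so that the intensity factor on these cells grows from $1$ to $1+\eps$.
Let $Y$ be the resulting increase of the nullity, and set $y\coloneqq\vt\eps N|\cP'|$.

The nullity increases when the arriving row is already in the row space.
If no block of $\cP'$ is rich, this happens at rate at most $\vt N|\cP'|/8$ throughout.
In reversed time, each row meeting $\cP'$ leaves at rate at least $1/2$, and the nullity decreases if it is cyclic.
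If all blocks of $\cP'$ are dense, this happens at rate at least $\vt N|\cP'|/2$ throughout.
Stop each process when its rate bound first fails, and compare with a Poisson variable.
This gives
\[
\P(\text{none is rich},\,Y\ge y/4)+\P(\text{all are dense},\,Y\le y/3)\le2e^{-\kappa y}.
\]
The first assertion is the case of a single block.

For the second, let $\cP'\subset\cP$ with $|\cP'|\ge\eps|G|$.
Then $\P(Y>y/3)\ge\exp(-\eps^5N|G|)/2$.
By~\eqref{eq:conc}, $Y$ deviates from its mean by $y/24$ with probability at most $2\exp(-\kappa\eps^4N|G|)$.
Hence $\E[Y]\ge7y/24$, and no block of $\cP'$ is rich with probability at most $4\exp(-\kappa\eps^4N|G|)$.
A union bound over the at most $2^{|G|}$ choices of $\cP'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wall}]
Fix the points based outside $G$.
Call them admissible if there exist a fixed set of pins as in Subsection~\ref{ssec:pin} and a set $\cP\subset G_2\cap U$ such that the hypothesis of Lemma~\ref{lem:rich} holds and every block of $P\cap G_3$ is within distance $r$ of $\cP\cup U^c$.

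Suppose that they are not admissible.
The points meeting both $P$ and $P^c$ are independent of $\Sg'$.
There are at most $2N|G|$ of them, except with probability $e^{-\kappa N|G|}$.
Given these points, there are at most $\exp(C\sqrt re^{-\sqrt r}N|G|)$ choices of $W$, and $2^{|G|}$ choices of $\cP$.
So $\Omega_H$ has conditional probability at most $\exp(-\eps^6N|G|)$.

It remains to prove~\eqref{eq:wall} in the admissible case, with $\E$ denoting conditional expectation.
By Lemma~\ref{lem:rich}, at most $\zeta|G|$ blocks of $P\cap G_3$ are not served, on average.
Apply Lemma~\ref{lem:relax} to $Q=\{x\mid\ell/4\le\dist(x,P^c)\le3\ell/4\}$.
The sum of $u_x$ within distance $2r$ of $\del A$ is at most $Cr^{d+1}\zeta|G|$.
In the rest of the proof we omit errors whose expectation is $O(\tau^3N|G|)$.

Let $\widetilde F\coloneqq(F^+\cap A)\cup(F\cap B\cap S)$.
Let $\tilde g$ be the dimension of the space of functions on $\widetilde F$ annihilating the rows contained in $\widetilde F$.
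By Lemma~\ref{lem:span}, the rank-nullity theorem, and~\eqref{eq:rows},
\[
z(\Sg')\le\chi_{\widetilde F}(\Z^d)+\tilde g\le\chi^+(A)+\chi_F(B)+\tilde g.
\]
Again by Lemma~\ref{lem:span} and the bound on $u_x$, we may restrict attention to functions vanishing within distance $r$ of $B$.
These are cocycles supported in $A$, so $\tilde g\le g(A)$.
Lemma~\ref{lem:energy} now gives
\[
\E[z(\Sg')]\le\E[\chi^+(A\cup B)+g(A)]-\cE(B).
\]

Each edge of $\del H$ joins a block $x\in P$ to a block $y$ in which $m_f=0$.
Summing~\eqref{eq:chain} over these edges and using $|G|\le C\ell^d|\del H|$, we conclude that
\[
\cE(B)\ge\kappa r^{-d}N(|\del H|-C\zeta|G|)\ge2\tau N|G|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
First let $c=c_*$ and $U=\Z^d$, let $G$ be a large box, and take $S=G_4$.
Apply Lemma~\ref{lem:span} with $\widetilde F=F\cap S$, and Lemma~\ref{lem:energy} with $B=G_3$.
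With~\eqref{eq:chibar}, they show that $z(\Sg')$ is negligible.
So $\bar z(c_*)\le C\zeta$ for large $L$.
This holds for every large $r$, which means that $\bar z(c_*)=o(1)$.

Next assume $(1_n)$.
Let $\Sg'=\Sg^1_n$, with no fixed pins, and let $G$ be the ball of radius $\ell$ around a block $x\in\Lm_n$.
By Lemma~\ref{lem:rich}, each block of $G_4$ is served except with probability $e^{-r}+o(1)$.
Lemma~\ref{lem:relax} gives $u_y\le Cr^{d+1}\zeta|G|\le\tau^3/r$ for all $y$ within distance $6$ of $x$.
Statement~1 follows from Lemma~\ref{lem:span} with $\widetilde F=F^+$.

For Statement~2, delete each row based in $x$ with probability $\zeta$.
With probability $1-o(1)$ we delete at most $\tau N$ rows, so the preceding paragraph applies to the thinned system.
By Lemma~\ref{lem:cavity}, the expected fraction of cells based in $x$ that lie in its perturbed row space is at least $m_*^K-\tau^2$.
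Restoring the deleted rows thus raises the perturbed nullity by at least $\zeta cN(m_*^K-\tau^2)$ on average.

The perturbation consists of at most $C\eps N|G|\le\zeta^2N$ vectors on average, and removing it lowers this gain by at most their number.
In the unperturbed system, the gain is at most the number of restored rows that are cyclic in $\Sg^1_n$.
The mean of this number is $\zeta$ times the quantity in Statement~2, which completes the proof.
\end{proof}

\section{Continuity in dimensions one and two}\label{sec:low}
\begin{proof}[Proof of Theorem~\ref{thm:low}]
Let $E_n$ be the set of cells $(v,I)$ with $v\in[-n,n]^d$.
Call a cell $\sg$ \textit{wired} if, for every large $n$, its boundary is spanned by the boundaries of the other cells of $X(t)$ and of all cells outside $E_n$.
Let $\theta^{\mathrm w}(t)\ge\theta(t)$ be the probability that a uniform cell $(0,I)$ is wired.
It is a decreasing limit of continuous nondecreasing functions, hence right-continuous.
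It therefore suffices to prove that $\delta\coloneqq\theta^{\mathrm w}(t)-\theta(t)$ vanishes.

Let $\rho_n$ be the rank of the boundaries of the present cells of $E_n$, minus their rank modulo the boundaries of all cells outside $E_n$.
It is bounded by the number of faces shared by $E_n$ and its complement, so $0\le\rho_n\le C_Ln^{d-1}$.
By Russo's formula, the derivative of $\E[\rho_n]$ in $t$ is $\E[M_n]$.
Here $M_n$ counts the cells of $E_n$ that are spanned by the other present cells of $E_n$ modulo the outside, but not without it.

Every wired cell of $E_n$ whose boundary is not filled by a finite chain of other present cells is counted by $M_n$.
If $\delta>0$, the ergodic theorem thus gives $\P(M_n\ge\delta|E_n|/2)\to1$.
For fixed $s$, the laws of the configuration in $E_n$ at times in $[t,t+sn^{-d/2}]$ have uniformly $L^2$-bounded densities with respect to the law at time $t$.
Hence the same convergence holds uniformly on this interval.
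Integrating, we get $C_Ln^{d-1}\ge sn^{-d/2}\delta|E_n|/4$ for large $n$.
Since $d\le2$ and $s$ is arbitrary, this is impossible.
\end{proof}

\appendix
\section{Sparse cycles}\label{sec:sparse}
In this section, we prove Lemma~\ref{lem:sparse}.
We start with a counting estimate, which uses $k\ge2$.
For any finite set $V$ of faces,
\begin{equation}\label{eq:LW}
a\,\#\{\text{cells }\sg\subset V\}\le C|V|(|V|/N)^{1/k}.
\end{equation}
Indeed, describe a cell with ordered directions by the $k+1$ coordinates $(v,v+s_1,s_2,\dots,s_k)$.
Omitting any one of them leaves a description of one of its faces.
By the Loomis--Whitney inequality~\cite{LW49}, there are at most $C|V|^{1+1/k}$ such cells, and $a\le CN^{-1/k}$.

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
We claim that there are constants $r_0$ and $\vt$ such that a block $x$ has the following property with probability $1-o(1)$.
Let $u\le\vt$, and let $\Gamma$ be a set of points of $\omega$.
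Suppose that, within distance $r_0$ of $x$, no face belongs to exactly one element of $\Gamma$ and no block meets more than $uN$ of them.
Then $x$ meets at most $\max\{u/2,e^{-r}\}N$ elements of $\Gamma$.
The lemma follows by calling a block bad if this property fails somewhere within distance $r$, and iterating it $\lfloor r/r_0\rfloor-1$ times.

Suppose that $\Gamma$ violates the property, and let $\eta\coloneqq1/(200Kk)$.
Let $\Gamma_i$ consist of the elements meeting the ball of radius $6i$ around $x$.
Since $|\Gamma_i|\le2(12i+1)^d|\Gamma_0|$, there is $i\le C$ with $|\Gamma_{i+1}|\le(1+\eta)|\Gamma_i|$.
This determines $r_0$.
The number $p\coloneqq|\Gamma_{i+1}|$ satisfies $e^{-r}N\le p\le C\vt N$.

The expected number of points near $x$ lying on a circuit of bounded length in the incidence graph is $o(N)$.
This includes repeated cells.
We may therefore assume that there are at most $\eta p$ such points.

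Make $\Gamma_{i+1}$ into a simple graph by joining the elements through each face in a cyclic order.
Its degrees are at most $2K$.
Call an element defective if it is repeated or lies outside $\Gamma_i$.
There are at most $2\eta p$ defective elements.
Each of the others has $K\ge4$ distinct neighbors, one through each face.
A component with fewer than $1/\eta$ elements, none defective, yields a short circuit in the incidence graph.
Hence there are at most $4\eta p$ components.

Every connected graph of minimum degree at least three has a spanning tree in which at least a quarter of the vertices are leaves~\cite{KW91}.
Apply this after joining each defective element to all vertices of a new triangle.
We obtain at least $p/4-8\eta p\ge p/5$ original leaves that are not defective.
Among them there is an independent set $T$ of size $\lceil p/(15K)\rceil$.
Then $\Gamma_{i+1}\setminus T$ has at most $4\eta p$ components, and it covers every face of every element of $T$.

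The expected number of sets of at most $p$ points near $x$ having a spanning forest with $b$ trees is at most $C^pN^b/b!$.
Given such a set, the Mecke formula and~\eqref{eq:LW} bound the expected number of choices of $T$ by $C^p(p/N)^{p/(15Kk)}$.
Summing over $b\le4\eta p$, the expected number of these configurations is at most
\[
\bigl\{C(p/N)^{1/(15Kk)-4\eta}\bigr\}^p\le2^{-p}
\]
if $\vt$ is small.
Summing over $p\ge e^{-r}N$ proves the claim.
\end{proof}

\section{Uniform bound on fluctuations}\label{sec:chain}
In this section, we prove Lemma~\ref{lem:chain} by the coarse-graining method of~\cite{Ch83,FFS84}.
This is the step that requires $d\ge3$.

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Let $M(A)$ be $\E[Z\mid\cF_A]$ or $\E[Z\mid\cF_{A^c}]$.
Adding a point changes $Z$ by at most one.
Apply~\eqref{eq:conc} conditionally on the points in the intersection of the two conditioning sets.
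This gives
\begin{equation}\label{eq:increment}
\P(|M(A)-M(A')|\ge y)\le4\exp\Bigl(-\kappa\min\Bigl\{\frac{y^2}{N|A\triangle A'|},y\Bigr\}\Bigr).
\end{equation}

Consider all sets $A$ in the statement with $|G|=p$, so that $|\del A|\le Cp$.
For $\lambda=1,2,4,\dots$, let $A^\lambda$ be the union of the dyadic cubes of side $\lambda$ that have more than half of their blocks in $A$.
The isoperimetric inequality in boxes gives three facts:
\begin{itemize}
\item $|A^\lambda\triangle A^{2\lambda}|\le C\lambda p$;
\item $A^\lambda$ is empty for $\lambda>Cp^{1/(d-1)}$;
\item the boundary of $A^\lambda$ consists of at most $Cp\lambda^{1-d}$ facets, each within distance $C\lambda$ of $G$.
\end{itemize}
List these facets in the order of a walk around a spanning tree of $G$.
The first is within distance $Cp$ of $x$, and the successive displacements have total length at most $Cp/\lambda$ in units of $\lambda$.
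Hence there are at most $p^C\exp(Cp\lambda^{1-d}\log2\lambda)$ possible pairs $(A^\lambda,A^{2\lambda})$.

Take $y=\tau^2Np\lambda^{-1/4}/20$ in~\eqref{eq:increment}.
The probability is at most $4\exp(-\kappa\tau^4Np\lambda^{-3/2})$.
Since $d\ge3$, we have $\lambda^{1-d}\log2\lambda\le C\lambda^{-3/2}$, and $p\lambda^{-3/2}\ge\kappa p^{1/4}$ on the relevant scales.
The sum of these probabilities over all pairs, scales, and $p$ is thus $o(1)$.
Outside the union of the corresponding events, summing the increments gives $|M(A)-M(\emptyset)|\le\tau^2Np/2$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACCFR83}
M. Aizenman, J. T. Chayes, L. Chayes, J. Fr\"ohlich, and L. Russo, \textit{On a sharp transition from area law to perimeter law in a system of random surfaces}, Comm. Math. Phys. \textbf{92} (1983), 19--69.
\bibitem{AKN87}
M. Aizenman, H. Kesten, and C. M. Newman, \textit{Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation}, Comm. Math. Phys. \textbf{111} (1987), 505--531.
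\bibitem{AW90}
M. Aizenman and J. Wehr, \textit{Rounding effects of quenched randomness on first-order phase transitions}, Comm. Math. Phys. \textbf{130} (1990), 489--528.
\bibitem{AL15}
L. Aronshtam and N. Linial, \textit{When does the top homology of a random simplicial complex vanish?}, Random Structures Algorithms \textbf{46} (2015), 26--35.
\bibitem{BC03}
M. Biskup and L. Chayes, \textit{Rigorous analysis of discontinuous phase transitions via mean-field bounds}, Comm. Math. Phys. \textbf{238} (2003), 53--93.
\bibitem{BK88}
J. Bricmont and A. Kupiainen, \textit{Phase transition in the 3d random field Ising model}, Comm. Math. Phys. \textbf{116} (1988), 539--572.
\bibitem{Ch83}
J. Chalker, \textit{On the lower critical dimensionality of the Ising model in a random field}, J. Phys. C \textbf{16} (1983), 6615--6622.
\bibitem{CEGHR23}
A. Coja-Oghlan, A. A. Erg\"ur, P. Gao, S. Hetterich, and M. Rolvien, \textit{The rank of sparse random matrices}, Random Structures Algorithms \textbf{62} (2023), 68--130.
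\bibitem{DZ24}
J. Ding and Z. Zhuang, \textit{Long range order for random field Ising and Potts models}, Comm. Pure Appl. Math. \textbf{77} (2024), 37--51.
\bibitem{DKS}
P. Duncan, M. Kahle, and B. Schweinhart, \textit{Homological percolation on a torus: plaquettes and permutohedra}, arXiv:2011.11903, 2020.
\bibitem{DS23}
P. Duncan and B. Schweinhart, \textit{A sharp deconfinement transition for Potts lattice gauge theory in codimension two}, arXiv:2308.07534, 2023.
\bibitem{FFS84}
D. S. Fisher, J. Fr\"ohlich, and T. Spencer, \textit{The Ising model in a random magnetic field}, J. Stat. Phys. \textbf{34} (1984), 863--870.
\bibitem{HKMT}
Y. Hiraoka, S. Kanazawa, J. Miyanaga, and K. Tsunoda, \textit{Large deviation principle for persistence diagrams of random cubical filtrations}, arXiv:2210.12469, 2022.
\bibitem{HST18}
Y. Hiraoka, T. Shirai, and K. D. Trinh, \textit{Limit theorems for persistence diagrams}, Ann. Appl. Probab. \textbf{28} (2018), 2740--2780.
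\bibitem{HT18}
Y. Hiraoka and K. Tsunoda, \textit{Limit theorems for random cubical homology}, Discrete Comput. Geom. \textbf{60} (2018), 665--687.
\bibitem{Im85}
J. Z. Imbrie, \textit{The ground state of the three-dimensional random-field Ising model}, Comm. Math. Phys. \textbf{98} (1985), 145--176.
\bibitem{IM75}
Y. Imry and S.-K. Ma, \textit{Random-field instability of the ordered state of continuous symmetry}, Phys. Rev. Lett. \textbf{35} (1975), 1399--1401.
\bibitem{KW91}
D. J. Kleitman and D. B. West, \textit{Spanning trees with many leaves}, SIAM J. Discrete Math. \textbf{4} (1991), 99--106.
\bibitem{LMR89}
L. Laanait, A. Messager, and J. Ruiz, \textit{Discontinuity of the Wilson string tension in the 4-dimensional lattice pure gauge Potts model}, Comm. Math. Phys. \textbf{126} (1989), 103--131.
\bibitem{LMP99}
J. L. Lebowitz, A. Mazel, and E. Presutti, \textit{Liquid--vapor phase transitions for systems with finite-range interactions}, J. Stat. Phys. \textbf{94} (1999), 955--1025.
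\bibitem{LM06}
N. Linial and R. Meshulam, \textit{Homological connectivity of random $2$-complexes}, Combinatorica \textbf{26} (2006), 475--487.
\bibitem{LP16}
N. Linial and Y. Peled, \textit{On the phase transition in random simplicial complexes}, Ann. of Math. (2) \textbf{184} (2016), 745--773.
\bibitem{LW49}
L. H. Loomis and H. Whitney, \textit{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{55} (1949), 961--962.
\bibitem{PS16}
B. Pittel and G. B. Sorkin, \textit{The satisfiability threshold for $k$-XORSAT}, Combin. Probab. Comput. \textbf{25} (2016), 236--268.
\bibitem{TZ00}
J.-P. Tillich and G. Z\'emor, \textit{Discrete isoperimetric inequalities and the probability of a decoding error}, Combin. Probab. Comput. \textbf{9} (2000), 465--479.
\bibitem{Wu00}
L. Wu, \textit{A new modified logarithmic Sobolev inequality for Poisson point processes and several applications}, Probab. Theory Related Fields \textbf{118} (2000), 427--438.
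\end{thebibliography}
\end{document}
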